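# Branching in Auslander–Reiten quivers is finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all but finitely many components of the Auslander–Reiten quiver of any Artin algebra are stable tubes or have the form ℤΔ with Δ an infinite Dynkin diagram. We also prove that in every regular component ℤΔ, the quiver Δ consists of a finite part and finitely many rays. Together with the construction of Crawley-Boevey and Ringel, this determines all shapes of regular components.

## 1. Introduction

Let $A$ be an Artin algebra, with Auslander–Reiten quiver $\Gamma$ and translation $\tau=D\mathrm{Tr}$. For an indecomposable module $X$, let $E(X)\to X$ be the minimal right almost split map. Let $\alpha(X)$ be the number of indecomposable summands of $E(X)$, counted with multiplicity.

A $\tau$-orbit, and each module in it, is *stable* if the orbit contains no projective and no injective module. A component is *regular* if all its modules are stable.

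The infinite Dynkin diagrams are $A_\infty, A_\infty^\infty, B_\infty, C_\infty, D_\infty$. In our convention, the end orbit of $\mathbb ZB_\infty$ occurs twice in the middle terms of the next orbit, and the roles are reversed in $\mathbb ZC_\infty$.

### Previous results

A regular component is either a stable tube (Happel–Preiser–Ringel [HPR]) or has the form $\mathbb Z\Delta$, where $\Delta$ is a connected locally finite valued quiver without oriented cycles (Zhang [Z]; see also Liu [L1]). Such a $\Delta$ is symmetrizable and is neither Dynkin nor Euclidean. Crawley-Boevey and Ringel [CBR] showed that a quiver $\Delta$ with these properties does occur, provided that

> **(∗)** after deleting finitely many vertices, $\Delta$ becomes a finite, possibly empty, disjoint union of trivially valued quivers of type $A_\infty$.

This leaves two questions, which go back to Ringel [R2] and to [CBR]; see also the survey [L2].

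1. Is (∗) necessary?
2. Are all but finitely many components of a given algebra tubes or of infinite Dynkin type?

The answers known to me all need extra hypotheses.

- The possible shapes are restricted for hereditary algebras (Ringel [R1]), for group algebras (Webb [W]), and for modules of finite complexity over self-injective algebras (Kerner–Zacharia [KZ]).
- A non-periodic regular component with infinite tree class has infinite Dynkin type if its growth numbers are smaller than the real root of $x^3-x-1$ (Zhang [Z]).
- Finiteness theorems are known for orbits containing directing modules (Skowroński [S]). They are also known for regular components with finitely many orbits and no module in the middle of a short chain (Reiten–Skowroński–Smalø [RSS]).
- For a tame algebra over an algebraically closed field, almost all indecomposables of each dimension lie in homogeneous tubes (Crawley-Boevey [CB]).

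Recent work proves the converse of the last statement [CCWX], and the existence of infinitely many components for representation-infinite algebras over perfect fields [CT]. Those results do not address the two questions.

### New results

We answer both questions affirmatively for every Artin algebra.

**Theorem A.** *For every $m$ there is a number $N(m)$ with the following property. Suppose $A$ has length at most $m$ as a left and as a right module. Then, outside a set of at most $N(m)$ $\tau$-orbits, every indecomposable module $X$ is stable and satisfies one of the following:*

- *$\alpha(X)\le 2$;*
- *$\alpha(X)=3$, and $X$ lies in a regular component $\mathbb ZD_\infty$ or $\mathbb ZB_\infty$.*

**Theorem B.** *Let $A$ and $m$ be as above.*

1. *All but at most $N(m)$ components of $\Gamma$ are stable tubes or have the form $\mathbb Z\Delta$ with $\Delta$ of infinite Dynkin type. In particular, at most $N(m)$ components have only finitely many $\tau$-orbits.*
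2. *If $\mathbb Z\Delta$ is a regular component, then $\Delta$ satisfies (∗).*

**Corollary C.** *Let $\Delta$ be a connected locally finite valued quiver without oriented cycles. Then $\mathbb Z\Delta$ is a regular component for some Artin algebra if and only if $\Delta$ is symmetrizable, is neither Dynkin nor Euclidean, and satisfies (∗).*

**Theorem D.** *For each $b$, all but finitely many modules of length at most $b$ in regular components lie in stable tubes or in components $\mathbb ZA_\infty$. In particular, only countably many components have any other shape.*

Corollary C combines Theorem B(2) with the known results stated above. My account of [CBR], [R2] and [L2] is from memory. Nothing below depends on those three papers except the "if" half of Corollary C.

### Method

Bautista, Liu and Paquette [BLP, 2.7, 4.13, 4.14] determine the regular components for representations of an infinite quiver by a mechanism that originates in [R1]. The translation preserves monomorphisms, so inequalities between dimensions propagate along $\tau$-orbits. Additivity on meshes then rules out branching.

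Over a general algebra, $\tau$ does not preserve monomorphisms. We show that along certain paths, called arches, it preserves inequalities between lengths up to a bounded error. Among modules of bounded length, it preserves them exactly away from a finite set (§3).

Infinitely many branching orbits would therefore give a rescaled limit in which the inequalities propagate exactly (§5). A strengthened form of the hereditary argument applies to this limit (§4).

## 2. Preliminaries

Modules are finitely generated, and we identify isomorphic modules. Write $|M|$ for composition length, and put $\tau^+=\tau$ and $\tau^-=\mathrm{Tr}D$. Fix $m$ as in Theorem A, and set
$$K=m^2+1,\qquad c=3m^3.$$

Besides the theorem of [HPR] and [Z], we use these standard facts from [ARS].

- **(F1)** If $X$ and $Y$ are stable, the multiplicity of $Y$ in $E(X)$ equals that of $\tau Y$ in $E(\tau X)$.
- **(F2)** An irreducible map $Y\to X$ with $X$ indecomposable extends to a minimal right almost split map $Y\oplus Y'\to X$.
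- **(F3)** (Harada–Sai) A composite of $2^b-1$ non-isomorphisms between indecomposables of length at most $b$ is zero.
- **(F4)** (Auslander) A component with bounded lengths is the whole Auslander–Reiten quiver of a block. Hence lengths are unbounded on a regular component.

The *orbit graph* has the $\tau$-orbits as vertices. Two orbits are adjacent if an arrow of $\Gamma$ joins members of them.

**Lemma 2.1.** *The lengths of adjacent modules in $\Gamma$ differ by a factor of at most $K$, and $\alpha(X)\le K^2$. Degrees are at most $2K^2$ in $\Gamma$, and at most $2K^2+2m$ in the orbit graph. At most $2m$ orbits are not stable.*

*Proof.* Let $\nu=DA\otimes_A-$, and let $P_\bullet(M)$ be the minimal projective resolution of $M$. There is an exact sequence
$$0\to\tau M\to\nu P_1(M)\to\nu P_0(M)\to\nu M\to0. \tag{2.1}$$
The module $P_i(M)$ has at most $m^i|M|$ indecomposable summands, so $|\nu P_i(M)|\le m^{i+1}|M|$. Thus $|\tau M|\le m^2|M|$ and $|E(X)|\le K|X|$. These bounds and their duals give the assertions about $\Gamma$.

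There are at most $m$ indecomposable projectives and at most $m$ indecomposable injectives. If a stable orbit is adjacent to the orbit of $X$, then translating an arrow shows that it contains a neighbour of $X$. This gives the remaining assertions. ∎

**Lemma 2.2.** *If $M'$ is a maximal submodule of $M$, then $\big||\tau^\pm M|-|\tau^\pm M'|\big|\le c$.*

*Proof.* Put $p_i(M)=|\nu P_i(M)|$. Then
$$p_i(M)=\sum_{S\text{ simple}}|\nu P_0(S)|\cdot\dim_{\operatorname{End}S}\operatorname{Ext}^i(M,S).$$
For a simple module $N$ we have $|\operatorname{Tor}_i(DA,N)|\le p_i(N)\le m^{i+1}$.

Consider a monomorphism with simple cokernel, or an epimorphism with simple kernel. By the long exact sequences, the values of $p_0$, $p_1$ and $|\nu(-)|$ at its two ends differ by at most $m^2$, $m^3$ and $m^2$ respectively. By (2.1), the values of $|\tau(-)|$ differ by at most $c$. Apply this to $M'\to M$ and to $DM\to DM'$. ∎

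## 3. Arches

Following Liu [L1], call a path $X_0\to\dots\to X_n$ of stable modules in $\Gamma$, with $n\ge1$, *presectional* if $X_{i-1}\oplus\tau X_{i+1}$ is a summand of $E(X_i)$ for $0<i<n$. By (F1), this notion is self-dual.

The next proof is a variant of the usual argument that sectional composites are nonzero; compare [ARS, VII.2] and [L1].

**Lemma 3.1.** *For a presectional path there is a non-isomorphism $g:X_0\to X_n$ with the following property. If $g=vu$ with $u:X_0\to M$ and $v:M\to X_n$, then $u$ is a split monomorphism, or $v$ is a split epimorphism, or some $X_i$ with $0<i<n$ is a summand of $M$.*

*Proof.* Put $Y_n=0$, and $Y_i=\tau X_{i+1}$ for $i<n$. For $i=n,\dots,1$ in turn, choose an almost split sequence
$$0\to Y_{i-1}\xrightarrow{(h_{i-1},\,*,\,*)^T}X_{i-1}\oplus Y_i\oplus Z_i\xrightarrow{(f_i,\,h_i,\,e_i)}X_i\to0 .$$
Here $h_n=0$, and for $i<n$ the irreducible map $h_i$ comes from the preceding sequence. This choice is possible by (F2) and presectionality. Put $g_i=f_i\cdots f_1$, $g_0=1$ and $g=g_n$.

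Suppose that $g=vu$ and that the last two alternatives fail. We show by descending induction that
$$g_i=v_iu+h_iw_i$$
for some $v_i:M\to X_i$ and $w_i:X_0\to Y_i$. Start with $v_n=v$.

For $i\ge1$, the map $v_i$ is not a split epimorphism. So we can write $v_i=f_iv_{i-1}+h_iv'+e_iv''$. Then
$$f_i(g_{i-1}-v_{i-1}u)-h_i(v'u+w_i)-e_iv''u=0.$$
Exactness gives $g_{i-1}-v_{i-1}u=h_{i-1}w_{i-1}$ for some $w_{i-1}$, which completes the step.

At $i=0$ we obtain $1=v_0u+h_0w_0$. Since $h_0w_0$ lies in the radical of $\operatorname{End}X_0$, the map $v_0u$ is invertible. ∎

An **arch** from $U$ to $V$ is a presectional path $U=X_0\to\dots\to X_n=V$ of stable modules such that
$$|X_i|>\max(|U|,|V|)\qquad(0<i<n).$$
In particular, every arrow between stable modules is an arch. Put
$$\delta=|V|-|U|,\qquad \delta^\pm=|\tau^\pm V|-|\tau^\pm U|.$$

**Lemma 3.2.** *For an arch, the map $g$ of Lemma 3.1 is injective or surjective, and $\delta\neq0$. Moreover,*
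$$-c\max(-\delta,1)\le\delta^\pm\le c\max(\delta,1). \tag{3.1}$$

*Proof.* Factor $g$ through its image. The inner modules of the arch are too long to be summands of the image, so Lemma 3.1 shows that $g$ is injective or surjective. As $g$ is not invertible, $\delta\ne0$.

By duality, we may assume $\delta>0$. Lemma 2.2, applied along a composition series of $V/g(U)$, gives $\delta^\pm\le c\delta$.

Choose a maximal submodule $V'$ of $V$ containing $g(U)$. Lemma 3.1, applied to $U\to V'\to V$, shows that $U$ is a summand of $V'$. Hence $|\tau^\pm U|\le|\tau^\pm V'|\le|\tau^\pm V|+c$. ∎

Call an arch **exceptional** if $\delta\delta^+<0$ or $\delta\delta^-<0$.

**Proposition 3.3.** *A family of pairwise vertex-disjoint exceptional arches whose ends have length at most $b$ has at most $4mbc\,2^b$ members.*

*Proof.* It suffices to treat finite families. Let $g_s:U_s\to V_s$ be the associated maps. By duality, and at the cost of a factor $4$, we may assume that all $g_s$ are injective and that
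$$|\tau^\varepsilon U_s|>|\tau^\varepsilon V_s|$$
for one fixed sign $\varepsilon$.

Choose epimorphisms $\pi_s$ from $V_s$ onto simple modules, with $\pi_sg_s=0$. At the cost of a factor $m$, we may assume that they all have the same target $S$. We must now bound the family by $bc\,2^b$.

For a set $I$ of indices, put $V_I=\bigoplus_{s\in I}V_s$ and $\pi_I=(\pi_s)_{s\in I}:V_I\to S$. Call $I$ *independent* if no $\pi_s$ with $s\in I$ factors through $\pi_{I\setminus\{s\}}$.

*Step 1: an independent set has at most $bc$ elements.*

Let $I\ne\emptyset$ be independent. Then $M=\ker\pi_I$ is a maximal submodule of $V_I$. Each $g_s$ with $s\in I$ factors as
$$U_s\xrightarrow{u_s}M\xrightarrow{v_s}V_s,$$
where $v_s$ is the projection. A section of $v_s$, with components $\sigma_t:V_s\to V_t$, would give $\pi_s=-\sum_{t\ne s}\pi_t\sigma_t$. So $v_s$ is not a split epimorphism.

Let $J$ be the set of $s\in I$ for which $u_s$ is a split monomorphism. For $s\in I\setminus J$, Lemma 3.1 gives an inner module $W_s$ of the $s$-th arch which is a summand of $M$. It satisfies $|W_s|\ge|V_s|+1$.

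The arches are disjoint, so the modules $U_s$ ($s\in J$) and $W_s$ ($s\in I\setminus J$) are pairwise non-isomorphic. By Krull–Schmidt, their direct sum is a summand of $M$. Therefore
$$\sum_{s\in J}|U_s|+\sum_{s\in I\setminus J}(|V_s|+1)\le\sum_{s\in I}|V_s|-1.$$
Since $|V_s|-|U_s|\le b-1$, it follows that $\#I\le b\cdot\#J$.

For $s\in J$, a retraction of $u_s$ restricts to $\ker\pi_J$. Hence $\bigoplus_{s\in J}U_s$ is a summand of $\ker\pi_J$, which is a maximal submodule of $V_J$. By Lemma 2.2,
$$\sum_{s\in J}(|\tau^\varepsilon V_s|+1)\le\sum_{s\in J}|\tau^\varepsilon U_s|\le|\tau^\varepsilon\ker\pi_J|\le\sum_{s\in J}|\tau^\varepsilon V_s|+c .$$
Thus $\#J\le c$ and $\#I\le bc$.

*Step 2: the family is a union of fewer than $2^b$ independent sets.*

Choose a minimal set $I_1$ such that every $\pi_s$ factors through $\pi_{I_1}$. By minimality, $I_1$ is independent. Remove it and repeat with the remaining indices, obtaining $I_2,I_3,\dots$.

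For $s\in I_{j+1}$ we have $\pi_s=\sum_{t\in I_j}\pi_t\varphi_t$, where the maps $\varphi_t:V_s\to V_t$ are non-isomorphisms. If some $s$ belonged to $I_{2^b}$, iterating this and applying (F3) would give $\pi_s=0$, which is false. ∎

## 4. Length patterns on trees

Let $T$ be a locally finite tree with a root $o$ and at least one edge. Write $v\sim w$ for adjacency, and put
$$\widehat T=\{(v,t)\in T\times\mathbb Z:\ t\equiv\operatorname{dist}(o,v)\bmod 2\}.$$
In all formulas, $t$ ranges over the integers of the appropriate parity.

A **length pattern** is a function $d:\widehat T\to\mathbb R_{>0}$ with the following three properties.

- **(L1)** $d(v,t-1)+d(v,t+1)=\sum_{w\sim v}d(w,t)$.
- **(L2)** $K^{-1}d(v,t)\le d(w,t+1)\le Kd(v,t)$ whenever $v\sim w$.
- **(L3)** Let $v_0,\dots,v_n$ be a path without backtracking, with $n\ge1$, and put $\delta(s)=d(v_n,s+n)-d(v_0,s)$. Suppose that for some $t$,
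$$d(v_i,t+i)>\max\big(d(v_0,t),\,d(v_n,t+n)\big)\qquad(0<i<n).$$
Then $\delta(t)\ge0$ implies $\delta(t\pm2)\ge0$, and $\delta(t)\le0$ implies $\delta(t\pm2)\le0$.

Fix a length pattern $d$. Let $v\neq w$ be vertices at distance $n$. Write $v\prec w$, and call $w$ *larger* than $v$, if $d(v,t)<d(w,t\pm n)$ for all $t$ and both signs.

Call the pair $v,w$ *steady* if each of the two differences
$$d(w,t+n)-d(v,t),\qquad d(v,t+n)-d(w,t)$$
has a sign ($+$, $0$ or $-$) independent of $t$. By (L3), adjacent vertices form a steady pair. Comparing the two signs gives the following alternative.

> **(4.1)** For a steady pair, either $v\prec w$, or $w\prec v$, or the difference $d(v,t+2n)-d(v,t)$ is always $\geq0$ or always $\le0$.

**Lemma 4.1.** *If $v$ has a larger neighbour $z$, then $v$ has at most one other neighbour, and that neighbour is not larger than $v$.*

*Proof.* By (L1),
$$\sum_{u\sim v,\ u\ne z}d(u,t)<\min\big(d(v,t-1),\,d(v,t+1)\big).$$
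So no other neighbour is larger than $v$. Suppose there were two other neighbours $u,u'$. Then (L1) at $u$ and $u'$ would give
$$2d(v,s)\le d(u,s-1)+d(u',s-1)+d(u,s+1)+d(u',s+1)<2d(v,s).\qquad∎$$

**Proposition 4.2.** *Suppose that $\inf_t d(o,t)>0$ and that $T$ has a vertex $x$ of degree at least $3$. Then $T$ is a Euclidean tree or $D_\infty$.*

*Proof.* It suffices to find $h:T\to\mathbb R_{>0}$ with
$$2h(v)=\sum_{w\sim v}h(w). \tag{4.2}$$
We recall the classical reason. If $T$ contains a Euclidean subtree $F$, pairing (4.2) with the null root of $F$ shows that $T=F$. Otherwise $T$ is Dynkin or $D_\infty$, and a Dynkin diagram has a nonsingular Cartan matrix.

By (L2), each function $d(v,\cdot)$ is bounded away from zero.

Suppose first that one of these functions is bounded on $t\ge0$ or on $t\le0$. By (L2), each of them is bounded on that half-line. Average $d(v,\cdot)$ over its first $N$ arguments there. Along a diagonal subsequence, these averages converge to positive numbers $h(v)$, and (L1) gives (4.2).

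From now on, assume that every $d(v,\cdot)$ is unbounded on both half-lines. This excludes the last alternative in (4.1).

*Step 1: $T$ is a star.* Adjacent vertices are comparable under $\prec$. By Lemma 4.1, all neighbours of $x$ are smaller than $x$. Applying the lemma repeatedly, we see that $T$ consists of $x$ and $k\ge3$ arms, finite or infinite, each decreasing away from $x$.

*Step 2: vertices on different arms are comparable.* Let $v_0,\dots,v_j=x,\dots,v_n$ be the path between two such vertices, and put $y_i(t)=d(v_i,t+i)$. For every $t$, these numbers increase strictly up to $i=j$ and then decrease strictly.

Suppose $y_0(t)\le y_n(t)$. Take the largest $i<j$ with $y_i(t)\le y_n(t)$. Then (L3) applies to $v_i,\dots,v_n$ and gives
$$y_0(t\pm2)\le y_i(t\pm2)\le y_n(t\pm2).$$
The opposite inequality propagates in the same way, and the same argument applies to the reversed path. So the pair is steady, and it is comparable by (4.1).

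*Step 3: passage to an eigenfunction.* Consider the set of functions $e:\widehat T\to\mathbb R_{>0}$ which satisfy (L1), (L2), $e(o,0)=1$, and
$$e(v,t)\le e(w,t\pm\operatorname{dist}(v,w))\qquad\text{whenever }v\prec w.$$
Here $\prec$ is still the relation defined by $d$. This set is convex and contains $d/d(o,0)$. By (L2), it is compact in the product topology.

The continuous map $e\mapsto e(\cdot,\cdot+2)/e(o,2)$ preserves the set. By the Schauder–Tychonoff theorem, it has a fixed point. A fixed point has the form $e(v,t)=\lambda^th(v)$, with $\lambda>0$ and $h>0$. Put $q=\max(\lambda,\lambda^{-1})$. Then
$$(q+q^{-1})h(v)=\sum_{w\sim v}h(w). \tag{4.3}$$
By Step 2, for $v,w$ on different arms,
$$\max\left(\frac{h(v)}{h(w)},\frac{h(w)}{h(v)}\right)\ge q^{\operatorname{dist}(v,w)}. \tag{4.4}$$
If $q=1$, we have (4.2).

*Step 4: $q>1$ is impossible.* Normalize $h(x)=1$, and put $[n]=(q^n-q^{-n})/(q-q^{-1})$. We do not count $x$ as a vertex of an arm.

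If the first vertex of an arm has value $a$, then by (4.3) its $i$-th vertex has value $[i]a-[i-1]$. This expression vanishes just beyond the end of a finite arm. So if the arm has at least $p-1$ vertices, then
$$a\ge[p-1]/[p],$$
with equality exactly when it has $p-1$ vertices.

Let $a_1\ge\dots\ge a_k$ be the first values on the arms. By (4.3) and (4.4),
$$\sum_j a_j=[2],\qquad a_j\ge q^2a_{j+1}.$$

- If $k\ge4$, then $a_4\ge1/[2]$ gives $[2]^2\ge1+q^2+q^4+q^6$, which is false. So $k=3$.
- If the third arm has at least two vertices, then $[2]\ge(1+q^2+q^4)[2]/[3]=q^2[2]$, which is false. So $a_3=1/[2]$ and $a_1+a_2=[3]/[2]$.
- If the second arm has at least three vertices, then $[3]/[2]\ge(1+q^2)[3]/[4]$. This says $q^2+q^{-2}\ge1+q^2$, which is false. Since $a_2>a_3$, the second arm has exactly two vertices.

Thus $a_2=[2]/[3]$ and $a_1=[5]/([2][3])$. Since $a_1>a_2$, the first arm has a third vertex $v$, and
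$$\frac{h(v)}{a_3}=[2]\big([3]a_1-[2]\big)=[5]-[2]^2=q^4+q^{-4}-1 .$$
This number lies strictly between $1$ and $q^4$. But $v$ has distance $4$ from the vertex of the third arm, contradicting (4.4). ∎

**Proposition 4.3.** *Suppose that $d$ is integer-valued and that $d(v,t)\ne d(w,t+1)$ whenever $v\sim w$. Then $T$ is $A_\infty$, some $A_n$, or a Euclidean tree.*

*Proof.* For an edge, the last alternative in (4.1) would give a strictly monotone sequence of positive integers indexed by $\mathbb Z$. So adjacent vertices are comparable.

There is no infinite path $v_0\succ v_1\succ\cdots$, because $d(v_i,t+i)$ would decrease strictly along it. By Lemma 4.1, a path that starts downwards continues downwards. This excludes $A_\infty^\infty$. It also excludes $D_\infty$, since the neighbours of a branch vertex are smaller than it. Now apply Proposition 4.2. ∎

## 5. Unfoldings and limits

Let $X$ lie in a regular component. Its **unfolding** is a rooted tree $T=T(X)$, together with indecomposable modules $M(v,t)$ for $(v,t)\in\widehat T$, such that
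$$M(o,0)=X,\qquad \tau M(v,t)=M(v,t-2),\qquad E(M(v,t+1))=\bigoplus_{w\sim v}M(w,t). \tag{5.1}$$

To construct it, give $o$ one child for each indecomposable summand of $E(X)$, with multiplicity, and extend the labels along $\tau$-orbits. Now suppose $v$ has parent $p$. The arrow $M(v,t-1)\to M(p,t)$ shows that $M(p,t)$ is a summand of $E(M(v,t+1))$. Remove one copy of it, and give $v$ one child for each remaining summand. By (F1), the last formula in (5.1) then holds for all $t$.

The unfolding has the following properties.

- It is unique up to isomorphism, by Krull–Schmidt.
- The degree of $v$ is $\alpha(M(v,t))$.
- Every module of the component occurs as a label.
- A path $v_0,\dots,v_n$ without backtracking gives presectional paths with vertices $M(v_i,t+i)$.

Suppose only that all orbits within distance $r$ of the orbit of $X$ are stable. Then the construction still works to depth $r$, with the last formula in (5.1) valid at depth less than $r$. If the construction can be completed without meeting a non-stable orbit, its labels exhaust the component, which is then regular.

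**Lemma 5.1.** *Let $\mathcal C$ be a regular component with unfolding $T$.*

1. *$T$ is neither a finite Dynkin tree nor a Euclidean tree.*
2. *If $T=A_\infty$, then $\mathcal C$ is a stable tube or $\mathbb ZA_\infty$.*
3. *If $T=A^\infty_\infty$, then $\mathcal C$ is $\mathbb ZA_\infty^\infty$ or $\mathbb ZC_\infty$.*
4. *If $T=D_\infty$, then $\mathcal C$ is $\mathbb ZD_\infty$ or $\mathbb ZB_\infty$.*

*Proof.* (1) Otherwise the adjacency matrix of $T$ has a positive eigenvector $h$ with eigenvalue $\rho\le2$. Put $s(t)=\sum_vh(v)|M(v,t)|$, summed over the vertices of the parity of $t$. Then $s(t-1)+s(t+1)=\rho s(t)$. So $s$ is positive and concave on $\mathbb Z$, hence constant. This contradicts (F4).

(2)–(4) A stable tube has unfolding $A_\infty$. So assume $\mathcal C=\mathbb Z\Delta$, which has no oriented cycles. We first show that $\Delta$ is infinite.

Suppose $T$ is $A_\infty$ or $D_\infty$. The distance from $v$ to the nearest leaf equals the distance from its orbit to the nearest orbit with $\alpha=1$. This distance is unbounded, so $\Delta$ is infinite.

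Suppose $T=A_\infty^\infty$, with vertex set $\mathbb Z$, and suppose $\Delta$ is finite. Then two of the arrows $M(v,v)\to M(v+1,v+1)$ are $\tau$-translates of each other. By (5.1), there are $p>0$ and $s$ such that $M(v+p,t+s)=M(v,t)$ for all $(v,t)$. Since there are no oriented cycles, $s\ne\pm p$.

Additivity gives $|M(v,t)|=f(t+v)+g(t-v)$ for functions $f,g$ on $2\mathbb Z$, and both are bounded below. The differences $f(a+s+p)-f(a)$ and $g(a+s-p)-g(a)$ are independent of $a$, so they vanish. Thus $f$ and $g$ are periodic, contradicting (F4).

So $\Delta$ is infinite. At each vertex of $\Delta$, the number $\alpha$ is the sum of the multiplicities of its neighbours.

If $\alpha\le2$ everywhere, then $\Delta$ is a line or a ray. All multiplicities are $1$, except that the end vertex of a ray may have its neighbour with multiplicity $2$. This gives (2) and (3).

In case (4), exactly one orbit has $\alpha=3$. Its middle terms are $L\oplus L'\oplus Y$ with $\alpha(L)=\alpha(L')=1$, and the orbit of $Y$ begins a trivially valued ray. We obtain $D_\infty$ if $L\not\cong L'$, and $B_\infty$ otherwise. ∎

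Call an indecomposable module $X$ **$r$-generic** if both of the following hold.

- **(G1)** Every orbit within distance $r$ of the orbit of $X$ is stable.
- **(G2)** Either $|X|>r$, or no exceptional arch with at most $r$ arrows has a vertex within distance $r$ of $X$ in $\Gamma$.

**Lemma 5.2.** *The number of orbits failing (G1) and the number of modules failing (G2) are bounded in terms of $m$ and $r$.*

*Proof.* The first assertion follows from Lemma 2.1.

If $X$ fails (G2), all modules on a witnessing arch have length at most $b=K^{2r}r$. Consider the exceptional arches with at most $r$ arrows and with all lengths at most $b$. Choose a maximal vertex-disjoint family of them. By Proposition 3.3, its union $F$ has at most $4mbc\,2^b(r+1)$ vertices.

Every witnessing arch meets $F$, so $X$ lies within distance $2r$ of $F$. Degrees in $\Gamma$ are at most $2K^2$, which gives the bound. ∎

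**Proposition 5.3.** *Let $X_r$ be an $r$-generic module over an algebra $A_r$, where $r\to\infty$ and all $A_r$ satisfy the same bound $m$. After passing to a subsequence, the following hold.*

1. *The partial unfoldings of the $X_r$ converge to a rooted tree $T$: each ball about the root eventually agrees with the corresponding ball of $T$.*
2. *With $M_r$ denoting their labels, the limits*
$$d(v,t)=\lim_r\frac{|M_r(v,t)|}{|X_r|}$$
*exist and form a length pattern.*

*Proof.* Degrees are at most $K^2$, so a diagonal argument gives $T$. It has an edge because $X_r$ is not projective.

For fixed $(v,t)$, the distance in $\Gamma$ from $X_r$ to $M_r(v,t)$ is bounded independently of $r$. By Lemma 2.1, the ratios lie in a compact subset of $\mathbb R_{>0}$. A second diagonal argument gives $d$, and (L1) and (L2) pass to the limit. We may also assume that $|X_r|$ tends to infinity or is constant.

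Take a path and a time $t$ as in (L3). The inequalities assumed there are strict, so the modules $M_r(v_i,t+i)$ form an arch for all large $r$.

If $|X_r|\to\infty$, divide (3.1) by $|X_r|$. In the limit,
$$-c\max(-\delta(t),0)\le\delta(t\pm2)\le c\max(\delta(t),0),$$
which gives (L3).

If $|X_r|$ is constant, each sequence $|M_r(v,t)|$ is eventually constant. So $\delta(t)\ne0$ by Lemma 3.2. By (G2), the arch is not exceptional for large $r$. Hence $\delta(t)\delta(t\pm2)\ge0$, which again gives (L3). ∎

## 6. Proofs of the theorems

Call $X$ a *fork* if $E(X)=L\oplus L'\oplus Y$ with three indecomposable summands and $\alpha(L)=\alpha(L')=1$.

### Proof of Theorem A

*Claim. There is $r=r(m)\ge2$ such that, if all modules of an orbit are $r$-generic, then each of them has $\alpha\le2$ or is a fork.*

Suppose not. For each $r\ge2$, choose a counterexample orbit over some algebra with bound $m$. By (F1) and (G1), both $\alpha$ and the property of being a fork are constant on this orbit. Let $X_r$ be a module of minimal length in it.

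Apply Proposition 5.3. Minimality gives $d(o,t)\ge1$ for all $t$, and the root has degree at least $3$. By Proposition 4.2, $T$ is Euclidean or $D_\infty$.

It is not $D_\infty$, because then $X_r$ would be a fork for large $r$. So $T$ is a finite Euclidean tree. For large $r$, the unfolding of $X_r$ is therefore complete and equal to $T$. This contradicts Lemma 5.1(1) and proves the claim.

Fix this $r$, and let $\mathcal B$ be the set of orbits containing a module which is not $r$-generic. It contains all non-stable orbits. By Lemma 5.2, its size is bounded in terms of $m$. It remains to count the orbits of forks outside $\mathcal B$.

Unfold at such a fork $X$. The root has two leaves and a third branch. Follow that branch as long as its vertices have degree $2$ and their orbits lie outside $\mathcal B$. There are three possibilities.

1. *The branch never ends.* Then the component is regular with unfolding $D_\infty$. By Lemma 5.1(4), it is $\mathbb ZD_\infty$ or $\mathbb ZB_\infty$.
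2. *It reaches a leaf or a fork outside $\mathcal B$.* Then the unfolding is complete, of type $D_n$ or $\widetilde D_n$. This contradicts Lemma 5.1(1).
3. *It reaches an orbit in $\mathcal B$.* Then a simple path in the orbit graph joins $\mathcal B$ to the orbit of $X$, and its inner vertices lie outside $\mathcal B$ and have $\alpha=2$.

In the third case, the inner vertices have at most two neighbours in the orbit graph, and the last vertex has $\alpha=3$. So the path is determined by its starting vertex and first edge. Hence at most $(2K^2+2m)\cdot\#\mathcal B$ orbits arise in this way. Adding them to $\mathcal B$ gives the required set. ∎

### Proof of Theorem B

(1) A component containing none of the excluded orbits is regular. By Theorem A, it is $\mathbb ZD_\infty$ or $\mathbb ZB_\infty$, or it has $\alpha\le2$ throughout. In the last case its unfolding is a path, and Lemma 5.1(1)–(3) gives the result.

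(2) The quivers of type $D_\infty$ and $B_\infty$ satisfy (∗). In all other cases, Theorem A shows that only finitely many vertices of $\Delta$ have $\alpha\ge3$. Delete a nonempty finite set containing them.

Since $\Delta$ is connected and locally finite, finitely many connected pieces remain, each adjacent to the deleted set. Their vertices have $\alpha\le2$, and so have at most two neighbours in $\Delta$.

Each infinite piece is therefore a ray whose vertices have exactly two neighbours in $\Delta$, both with multiplicity one. Such a ray is trivially valued. Deleting the finite pieces as well gives (∗). ∎

### Proof of Theorem D

Suppose that infinitely many modules of length at most $b$ lie in regular components other than tubes and $\mathbb ZA_\infty$. They satisfy (G1) for every $r$. By Lemma 5.2, we can choose among them $r$-generic modules $X_r$ of one fixed length $\ell$, with $r\to\infty$.

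Apply Proposition 5.3. The length pattern $\ell d$ is integer-valued, and it takes different values at the two ends of every arrow. By Proposition 4.3, $T$ is $A_\infty$, $A_n$ or Euclidean. A finite $T$ would equal $T(X_r)$ for large $r$, contrary to Lemma 5.1(1). So $T=A_\infty$.

Consequently, the trees $T(X_r)$ contain arbitrarily long paths which start at a leaf and run through vertices of degree $2$. By Lemma 5.1(1) and (2), $T(X_r)$ is neither $A_n$ nor $A_\infty$. So such a path continues to a first vertex $x_r$ of degree at least $3$. We obtain finite arms of unbounded length attached to the vertices $x_r$.

For large $r$, the tree $T(X_r)$ is therefore not $D_\infty$. So the labels of $x_r$ lie in one of the finitely many orbits excluded in Theorem A. Each such orbit determines the unfolding rooted at $x_r$, and this tree has only finitely many finite arms at its root. The arm lengths are thus bounded, a contradiction.

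The countability statement follows by letting $b$ vary, since only finitely many components are not regular. ∎
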